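\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Example}[Theorem]{Example}
\def\B{{\mathbb B}}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\om{\omega}
\def\Gm{\Gamma}
\def\gm{\gamma}
\def\eps{\varepsilon}
\def\MA{\operatorname{MA}}
\def\Aut{\operatorname{Aut}}
\def\vol{\operatorname{vol}}

\begin{document}
\title[Plurisubharmonic functions on coverings]{Bounded plurisubharmonic
functions on coverings and Myrberg's theorem for the ball}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A classical theorem of Myrberg \cite{My} decides by a count of orbit points
whether a Riemann surface has a Green function. The quotient of the unit disk
by a torsion-free Fuchsian group $\Gm$ has one, or equivalently carries a
nonconstant bounded subharmonic function, if and only if
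$\sum_{\gm\in\Gm}(1-|\gm(0)|)<\infty$. For a torsion-free discrete group $\Gm$
of automorphisms of the unit ball $\B^n\subset\C^n$ we put
$$P_\Gm(s)=\sum_{\gm\in\Gm}(1-|\gm(0)|^2)^s .$$
Subharmonic functions on $\B^n/\Gm$ are governed by $P_\Gm(n)$, just as in one
variable. For plurisubharmonic functions there is a gap. The convergence of
$P_\Gm(n)$ is necessary for the existence of a nonconstant bounded one. But the
natural construction, summing $|z|^2-1$ over $\Gm$, needs the convergence of
$P_\Gm(1)$.

The purpose of this paper is to close this gap for Galois coverings of ball
quotients of finite volume. We prove that {\it if $\Gm$ is a normal subgroup of
a lattice and $P_\Gm(s)<\infty$ for some $s<n$, then $\B^n/\Gm$ carries a
nonconstant bounded plurisubharmonic function}. We also show that $s=n$ cannot
be allowed. The proof uses very little about the ball, and it yields the same
conclusion for {\it every Galois covering of a compact K\"ahler manifold whose
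group has exponential growth}.

Function theory on ball quotients of infinite volume was studied by Chen
\cite{Ch}. Dey and Kapovich \cite{DK} obtained strictly plurisubharmonic
functions from Patterson--Sullivan measures when $P_\Gm(s)<\infty$ for some
$s<1$. When the limit set omits a point of the sphere, a local peak function can
be used instead. For $n\ge2$ neither method applies to a nontrivial normal
subgroup of a lattice, because its limit set is the whole sphere and its series
diverges for $s<n/2$ (see \cite{Ro}).

On coverings of general compact manifolds, harmonic functions are well
understood. Lyons and Sullivan \cite{LS} found nonconstant bounded ones on every
nonamenable Galois covering. Polymerakis \cite{P}, following the work of Amir
and Kozma \cite{AK} on Cayley graphs, found nonconstant positive ones when the
group has exponential growth. In contrast, the constructions of plurisubharmonic
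functions known to us start from additional structure, such as negative
curvature, a linear representation (\cite{EKPR}), or an isometric action on a
Hilbert space without fixed points (\cite{Mo}, \cite{KS}). The last two do not
directly give bounded functions. Our hypothesis involves only the growth of the
group.

The paper is organized as follows. The results we borrow are stated in Section
\ref{S:br}. In Section \ref{S:ef} we take a complete K\"ahler manifold $(M,\om)$
of bounded curvature and consider an extremal $\om$-plurisubharmonic function
$v\le0$ that equals $-A$ on a fixed open set. We prove that $v$ vanishes outside
a set of volume at most $CA^n$. The reason is that, by Stokes' formula, this
volume reappears as Monge--Amp\`ere mass on a fixed compact set. Related ideas
were used on pseudoconcave manifolds by Napier and Ramachandran \cite{NR} and,
with Monge--Amp\`ere measures, by Dingoyan \cite{Di}.

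In Section \ref{S:cov} we play this polynomial bound against the growth of the
group. If the growth is exponential, then $|v|$ falls from $A$ to $\sqrt A$ in
$O(\log A)$ steps, so at some step it loses a fixed proportion of its size. We
renormalize at that step and let $A\to\infty$. The form $\om$ disappears in the
limit, and we obtain the main result, Theorem \ref{T:main}. The passage from
exponential decay along a path to a nonconstant limit is the same in spirit as
in \cite{AK} and \cite{P}. A different normalization shows that every infinite
Galois covering of a compact K\"ahler manifold carries a nonconstant
plurisubharmonic function of at most linear growth.

Section \ref{S:ball} contains the theorem on ball quotients and two examples.
They show that when $P_\Gm(s)$ converges for $s=n$ and for no smaller $s$, both
answers occur.

Two limitations should be mentioned. The functions we construct are upper
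semicontinuous, and we do not claim that they are continuous. We also do not
know whether the theorem on ball quotients holds for arbitrary discrete groups.

\section{Background results}\label{S:br}

\subsection{Quasi-plurisubharmonic functions}

Throughout, $(M,\om)$ is a connected K\"ahler manifold of dimension $n$. Volumes
and integrals of functions refer to the measure $\om^n$. For $\eps>0$ a function
$v\not\equiv-\infty$ is called {\it $\eps\om$-plurisubharmonic} if $v+\eps\phi$
is plurisubharmonic whenever $\phi$ is a local potential of $\om$, that is,
$dd^c\phi=\om$.

If $u$ is a nonconstant plurisubharmonic function bounded above, then $e^u$ is
nonconstant, plurisubharmonic and bounded. So it suffices to construct functions
that are bounded above.

The following compactness theorem is \cite[Theorem 3.2.12]{H}, applied along
chains of coordinate balls.

\begin{Theorem}\label{T:comp}
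Let $u_j$ be $\eps_j\om$-plurisubharmonic functions on $M$, where $\eps_j\to0$.
Suppose that one of the following holds:
\begin{enumerate}
\item $u_j\le0$, and the integrals $\int_B|u_j|$ are bounded for some nonempty
open set $B$;
\item the sequence $\{u_j\}$ is bounded in $L^1_{loc}(M)$.
\end{enumerate}
Then a subsequence converges in $L^1_{loc}(M)$ to a plurisubharmonic function.
\end{Theorem}

\subsection{Monge--Amp\`ere measures}

For a bounded $\om$-plurisubharmonic function $v$, Bedford and Taylor \cite{BT}
define the closed positive currents $(\om+dd^cv)^j$ inductively by the rule
$dd^cv\wedge T=dd^c(vT)$. We write $\MA(v)=(\om+dd^cv)^n$.

We need three local properties of this measure: the Chern--Levine--Nirenberg
inequality, Demailly's inequality for the maximum, and balayage. They can be
found in \cite{BT} and \cite{GZ}.

\begin{Theorem}\label{T:bt}
Let $v$ and $w$ be bounded $\om$-plurisubharmonic functions on $M$.
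\begin{enumerate}
\item For every compact set $K\subset M$ there is a constant $C_K$, independent
of $v$, such that $\int_K\MA(v)\le C_K(1+\sup|v|)^n$.
\item $\MA(\max\{v,w\})\ge{\bf 1}_{\{v\ge w\}}\MA(v)+{\bf 1}_{\{v<w\}}\MA(w)$.
\item Let $D$ be a relatively compact ball in a chart on which $\om=dd^c\phi$.
There is an $\om$-plurisubharmonic function $\tilde v\ge v$ on $M$, equal to $v$
outside $D$, such that $\MA(\tilde v)=0$ and
$\tilde v+\phi\le\sup_{\overline D}(v+\phi)$ on $D$.
\end{enumerate}
\end{Theorem}

\subsection{Exhaustion functions}

Completeness and the bound on the curvature enter only through the next result
(see \cite{T}).

\begin{Theorem}\label{T:tam}
A complete noncompact Riemannian manifold of bounded sectional curvature has a
smooth proper function $\rho\ge0$ whose gradient and Hessian are bounded.
\end{Theorem}

Every covering of a compact K\"ahler manifold and every ball quotient is a
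complete K\"ahler manifold of bounded curvature. So is every covering of a
smooth quasi-projective variety, with the pull-back of a metric of Poincar\'e
type (see \cite{TY}).

\subsection{Growth of groups}

Let $G$ be a group with a finite symmetric generating set $\Sigma$. We denote by
$|g|$ the word length and by $V(k)$ the number of elements with $|g|\le k$.
Since $V$ is submultiplicative, the limit $h=\lim k^{-1}\log V(k)$ exists and
\begin{equation}\label{e:growth}
V(k)\ge e^{hk}\qquad\text{for all }k.
\end{equation}
The group has {\it exponential growth} if $h>0$. Every nonamenable group
contains a finitely generated nonamenable subgroup, and such a subgroup has
exponential growth. At the other extreme, if $V$ is bounded by a polynomial,
then by Gromov's theorem \cite{Gr} the group has a nilpotent subgroup of finite
index.

\subsection{Poincar\'e series}

We equip $\B^n$ with its invariant K\"ahler metric. For a discrete group
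$\Gm\subset\Aut(\B^n)$ let
$$s(\Gm)=\inf\{s>0:\,P_\Gm(s)<\infty\}.$$
Always $s(\Gm)\le n$, and $s(\Gm)=n$ for lattices.

The Green function of the invariant Laplacian with pole at $0$ is comparable to
$(1-|z|^2)^n$ near the sphere (\cite{St}), and the Green function of a quotient
is its sum over the group. So the usual characterization of nonparabolic
manifolds (\cite{Gri}) takes the following form.

\begin{Theorem}\label{T:lin}
Let $\Gm\subset\Aut(\B^n)$ be discrete and torsion-free. Then $\B^n/\Gm$ carries
a nonconstant bounded subharmonic function if and only if $P_\Gm(n)<\infty$.
\end{Theorem}

A Galois covering of a compact Riemannian manifold with group $\Z^d$ carries
such a function if and only if $d\ge3$ (\cite{LS}). Finally, we need a theorem
of Roblin \cite{Ro}.

\begin{Theorem}\label{T:rob}
Let $\Gm$ be a normal subgroup of a nonelementary discrete group
$\Lambda\subset\Aut(\B^n)$. If $\Lambda/\Gm$ is amenable, then
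$s(\Gm)=s(\Lambda)$.
\end{Theorem}

\section{Extremal functions with small support}\label{S:ef}

In this section $M$ is complete, noncompact and of bounded sectional curvature,
and $B$ is a nonempty relatively compact open subset of $M$.

By spreading a cut-off function over a distance of order $A$, one easily gets an
$\om$-plurisubharmonic function that equals $-A$ on $B$ and has compact support.
However, the volume of this support may be exponentially large in $A$. The
extremal function does much better.

\begin{Theorem}\label{T:vol}
There is a constant $C_0$ with the following property. For every $A\ge1$ there
is an $\om$-plurisubharmonic function $v_A$ on $M$ with compact support such
that $-A\le v_A\le0$, $v_A=-A$ on $B$, and
$$\vol\{v_A<0\}\le C_0A^n .$$
\end{Theorem}

\begin{proof}
Fix a continuous function $\chi:M\to[0,1]$ with compact support $K$ such that
$\chi=1$ on $B$. Let $f=-A\chi$ and
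$$v=\sup\{\psi:\,\psi\text{ is $\om$-plurisubharmonic on $M$ and }\psi\le f\}.$$
The constant $-A$ is a competitor. Since $f$ is continuous, the upper
semicontinuous regularization of $v$ is also a competitor. Hence $v$ is
$\om$-plurisubharmonic, $-A\le v\le f\le0$, and $v=-A$ on $B$.

Let us show that $v$ has compact support. Take $\rho$ from Theorem \ref{T:tam}
and a smooth function $\kappa:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to
$0$ on $[2,\infty)$. For $R\ge1$ the function $\psi=-A\kappa(\rho/R)$ has
compact support, and $dd^c\psi\ge-CAR^{-1}\om$ with $C$ independent of $R$. If
$R$ is large, then $\psi$ is $\om$-plurisubharmonic and equals $-A$ on $K$. Thus
$\psi\le f$, and so $\psi\le v\le0$.

Next we show that $\MA(v)=0$ on the open set $\{v<f\}$. Let $v(x)<f(x)$ and let
$\phi$ be a potential of $\om$ near $x$. Since $v$ is upper semicontinuous and
$f$ is continuous, there is a small ball $D$ centered at $x$ with
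$$\sup_{\overline D}(v+\phi)<\inf_{\overline D}(f+\phi).$$
The function $\tilde v$ of Theorem \ref{T:bt}(3) is then a competitor. Therefore
$\tilde v=v$, and $\MA(v)=0$ on $D$.

Put $U=\{v<0\}$. On $U\setminus K$ we have $v<0=f$, so
\begin{equation}\label{e:in}
\int_U\MA(v)\le\int_K\MA(v)\le C_K(1+A)^n .
\end{equation}
Since $\max\{v,0\}=0$, Theorem \ref{T:bt}(2) with $w=0$ gives
\begin{equation}\label{e:out}
\MA(v)\le\om^n\qquad\text{on }M\setminus U .
\end{equation}

Finally,
$$\MA(v)-\om^n=dd^c\Big(v\sum_{j=0}^{n-1}(\om+dd^cv)^j\wedge\om^{n-1-j}\Big).$$
The current in parentheses is supported in the support $L$ of $v$. Applying both
sides to a test function equal to $1$ near $L$, we get $\int_L\MA(v)=\vol L$. By
(\ref{e:in}) and (\ref{e:out}),
$$\vol L=\int_U\MA(v)+\int_{L\setminus U}\MA(v)\le
C_K(1+A)^n+\vol(L\setminus U).$$
Hence $\vol U\le 2^nC_KA^n$, and we take $v_A=v$.
\end{proof}

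Now suppose that a group $G$ acts on $M$ properly discontinuously by holomorphic
isometries. We measure the size of $v_A$ along the orbit of $B$ by the numbers
$$m_A(g)=\frac1{\vol B}\int_{gB}|v_A|,\qquad g\in G.$$

\begin{Corollary}\label{C:sum}
We have $m_A(1)=A$, and there is a constant $C_1\ge1$ such that for all $A\ge1$
$$\sum_{g\in G}m_A(g)\le C_1A^{n+1}.$$
\end{Corollary}

\begin{proof}
The number $N$ of elements $g$ with $gB\cap B\ne\emptyset$ is finite, and every
point of $M$ lies in $gB$ for at most $N$ elements $g$. So the sum is at most
$N(\vol B)^{-1}\int_M|v_A|$. By Theorem \ref{T:vol} the last integral does not
exceed $C_0A^{n+1}$.
\end{proof}

\section{Plurisubharmonic functions on coverings}\label{S:cov}

We can now prove the main result. The quotient $M/G$ is not required to be
compact.

\begin{Theorem}\label{T:main}
Let $M$ be a connected complete K\"ahler manifold of bounded sectional
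curvature. Suppose that a finitely generated group $G$ of exponential growth
acts on $M$ properly discontinuously by holomorphic isometries. Then $M$ carries
a nonconstant bounded plurisubharmonic function.
\end{Theorem}

\begin{proof}
Since $G$ is infinite, $M$ is not compact. Fix a set $B$ as in Section
\ref{S:ef} and a finite symmetric generating set $\Sigma$, and let $h>0$ be as
in (\ref{e:growth}).

For $A>1$ let $k$ be the least integer with $e^{hk}\ge C_1A^{n+1}$. We take $A$
so large that
$$k\le\frac{n+2}{h}\log A .$$
By (\ref{e:growth}) and Corollary \ref{C:sum} there is $g\in G$ with $|g|\le k$
and $m_A(g)\le1$. Join $1$ to $g$ by a path $1=g_0,g_1,\dots,g_l=g$, where
$l\le k$ and $g_{i+1}=g_i\sigma_i$ with $\sigma_i\in\Sigma$.

Let $j$ be the first index with $m_A(g_j)<\sqrt A$. Since $m_A(g_0)=A$, we have
$1\le j\le k$ and
$$\prod_{i=0}^{j-1}\frac{m_A(g_{i+1})}{m_A(g_i)}<A^{-1/2}.$$
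Hence there is an index $i<j$ such that
\begin{equation}\label{e:drop}
m_A(g_i)\ge\sqrt A\qquad\text{and}\qquad
\frac{m_A(g_i\sigma_i)}{m_A(g_i)}\le A^{-1/(2k)}\le q,
\end{equation}
where $q=e^{-h/(2n+4)}<1$ does not depend on $A$.

Consider the function
$$u_A=\frac{v_A\circ g_i}{m_A(g_i)}\le0 .$$
Since $g_i$ preserves $\om$, it follows from (\ref{e:drop}) that $u_A$ is
$A^{-1/2}\om$-plurisubharmonic and that
$$\int_Bu_A=-\vol B,\qquad\int_{\sigma_iB}u_A\ge-q\vol B .$$

The set $\Sigma$ is finite, so we can let $A\to\infty$ along a sequence for
which $\sigma_i$ is always the same element $\sigma$. By Theorem
\ref{T:comp}(1), a subsequence of the $u_A$ converges in $L^1_{loc}(M)$ to a
plurisubharmonic function $u\le0$. The mean value of $u$ is $-1$ on $B$ and at
least $-q$ on $\sigma B$. Thus $u$ is not constant, and $e^u$ is the required
function.
\end{proof}

\begin{Corollary}\label{C:cov}
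Let $X$ be a compact K\"ahler manifold or a smooth quasi-projective variety.
Every connected Galois covering of $X$ whose group has exponential growth, and
in particular every nonamenable one, carries a nonconstant bounded
plurisubharmonic function.
\end{Corollary}

\begin{proof}
The group of the covering is finitely generated. Pull back a complete K\"ahler
metric of bounded curvature from $X$ and apply Theorem \ref{T:main}.
\end{proof}

Read in the opposite direction, this restricts the fundamental groups of
manifolds with many entire curves.

\begin{Corollary}\label{C:oka}
If $X$ is a connected Oka manifold that is compact K\"ahler or quasi-projective,
then $\pi_1(X)$ has subexponential growth.
\end{Corollary}

\begin{proof}
The universal covering of $X$ is an Oka manifold, so any two of its points lie
on a holomorphic image of $\C$ (see \cite{Fo}). A bounded subharmonic function
on $\C$ is constant. Hence all bounded plurisubharmonic functions on the
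universal covering are constant, and Corollary \ref{C:cov} applies.
\end{proof}

The covering of a torus by $\C^n$ shows that Corollary \ref{C:cov} needs some
condition on the group. If we allow linear growth of the function, no condition
is needed.

\begin{Theorem}\label{T:all}
Let $M$ be a connected infinite Galois covering of a compact K\"ahler manifold,
and let $x_0\in M$. Then there is a nonconstant plurisubharmonic function $u$ on
$M$ such that $u(x)\le C(1+\operatorname{dist}(x_0,x))$ for some constant $C$.
\end{Theorem}

\begin{proof}
Let $G$ be the group of the covering. Choose a compact set $K_0$ with $GK_0=M$
and a relatively compact open set $B\supset K_0$. The finite set
$\Sigma=\{g:\,gB\cap B\ne\emptyset\}$ is symmetric, contains $1$ and generates
$G$.

Suppose first that $V(k)/k^n$ is bounded. By Gromov's theorem $G$ has an
infinite finitely generated nilpotent subgroup $G_1$ of finite index. Such a
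group has a nonzero homomorphism to $\Z$. This gives a nonzero class in
$H^1(M/G_1,\R)$ that vanishes on $M$. Since $M/G_1$ is compact and K\"ahler, the
class is represented by the real part of a holomorphic $1$-form. A primitive of
its pull-back is a nonconstant Lipschitz pluriharmonic function on $M$.

Now suppose that $V(k)/k^n\to\infty$ along a sequence of integers $k$. For such
$k$ define $A$ by $V(k)=3C_1A^n$, so that $A/k\to\infty$. Put
$\Omega=\bigcup_{\sigma\in\Sigma}\sigma B$ and
$$b_A(g)=\int_{g\Omega}|v_A+m_A(g)| .$$
Since $v_A$ has compact support, only finitely many of these numbers are
nonzero. Let $b=b_A(g_*)$ be the largest of them. For $\sigma\in\Sigma$ we have
$g\sigma B\subset g\Omega$, and therefore
\begin{equation}\label{e:lip}
|m_A(g\sigma)-m_A(g)|\le\frac b{\vol B},\qquad g\in G .
\end{equation}

By Corollary \ref{C:sum} at most $2C_1A^n$ elements satisfy $m_A(g)\ge A/2$.
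Hence $m_A(g)<A/2$ for some $g$ with $|g|\le k$. Since $m_A(1)=A$, inequality
(\ref{e:lip}) gives
$$b\ge\frac{A\vol B}{2k}\longrightarrow\infty .$$

The function
$$u_A=\frac{v_A\circ g_*+m_A(g_*)}{b}$$
is $b^{-1}\om$-plurisubharmonic and satisfies
\begin{equation}\label{e:norm}
\int_Bu_A=0,\qquad\int_\Omega|u_A|=1 .
\end{equation}
Moreover, by (\ref{e:lip}), for every $g\in G$
\begin{equation}\label{e:l1}
\int_{gB}|u_A|\le
\frac{b_A(g_*g)+|m_A(g_*g)-m_A(g_*)|\vol B}{b}\le1+|g| .
\end{equation}

By Theorem \ref{T:comp}(2), a subsequence converges in $L^1_{loc}(M)$ to a
plurisubharmonic function $u$, which also satisfies (\ref{e:norm}) and
(\ref{e:l1}). By (\ref{e:norm}) it is not constant. The sub-mean value
inequality, applied to $u\circ g$ on finitely many coordinate balls in $B$,
gives $u\le C(1+|g|)$ on $gK_0$. It remains to note that
$|g|\le C(1+\operatorname{dist}(x_0,x))$ for $x\in gK_0$, because $M/G$ is
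compact.
\end{proof}

\section{Application to ball quotients}\label{S:ball}

The following theorem is the analogue of Myrberg's theorem announced in the
introduction. The lattice need not be cocompact.

\begin{Theorem}\label{T:myr}
Let $\Gm$ be a torsion-free normal subgroup of a lattice
$\Lambda\subset\Aut(\B^n)$, and let $M=\B^n/\Gm$.
\begin{enumerate}
\item If $P_\Gm(s)<\infty$ for some $s<n$, then $M$ carries a nonconstant
bounded plurisubharmonic function.
\item If $M$ carries such a function, then $P_\Gm(n)<\infty$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Under the assumption of the first part, $s(\Gm)<n=s(\Lambda)$. By Theorem
\ref{T:rob} the group $\Lambda/\Gm$ is not amenable, so it contains a finitely
generated subgroup of exponential growth. Since $\Lambda$ is discrete, this
subgroup acts on $M$ properly discontinuously by holomorphic isometries. The
manifold $M$ is complete and has constant holomorphic sectional curvature. Thus
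Theorem \ref{T:main} applies.

A plurisubharmonic function on a K\"ahler manifold is subharmonic, so the second
part follows from Theorem \ref{T:lin}.
\end{proof}

\noindent{\bf Remark.} The proof of the first part works for any nonelementary
discrete group $\Lambda$ and any torsion-free normal subgroup $\Gm$ with
$s(\Gm)<s(\Lambda)$.

\medskip

When $n=1$, the converse of the second part is true by Myrberg's theorem. Our
first example shows that it is false when $n=2$, so the first part cannot be
extended to $s=n$.

\begin{Example}\label{E:no}
There is a normal subgroup $\Gm$ of a torsion-free cocompact lattice in
$\Aut(\B^2)$, with quotient group $\Z^4$, such that $P_\Gm(2)<\infty$ and all
bounded plurisubharmonic functions on $\B^2/\Gm$ are constant.

The Cartwright--Steger surface $\B^2/\Pi$ is a smooth compact arithmetic ball
quotient of irregularity one (see \cite{CKY}). Its Albanese map onto an elliptic
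curve $\C/L$ lifts to a nonconstant holomorphic function $f$ on $\B^2$ such that
$f\circ\gm-f$ is a constant in $L$ for every $\gm\in\Pi$.

Since $\Pi$ is arithmetic, its commensurator is dense in $\Aut(\B^2)$ (see
\cite{Ma}). If $df\wedge d(f\circ c)$ vanished identically for all $c$ in the
commensurator, then it would vanish for all $c\in\Aut(\B^2)$. This is
impossible, because the stabilizer of a point where $df\ne0$ acts transitively
on the complex lines in the cotangent space. So we can choose $c$ in the
commensurator such that $F=(f,f\circ c)$ has rank two somewhere.

The group $\Lambda=\Pi\cap c^{-1}\Pi c$ is a torsion-free cocompact lattice. For
$\gm\in\Lambda$ we have $F\circ\gm=F+\tau(\gm)$, where
$\tau:\Lambda\to L\times L$ is a homomorphism. The image of the induced map
$$\B^2/\Lambda\longrightarrow\C^2/\tau(\Lambda)$$
is a compact analytic set with interior points. Hence this map is onto, its
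target is compact, and $\tau(\Lambda)\cong\Z^4$. Let $\Gm=\ker\tau$ and
$M=\B^2/\Gm$. Since $M$ is a $\Z^4$-covering of a compact manifold, Theorem
\ref{T:lin} and the statement following it give $P_\Gm(2)<\infty$.

The map $F$ induces a proper surjective holomorphic map $p:M\to\C^2$. Over the
complement of a proper analytic set $Z\subset\C^2$ it is a finite unbranched
covering. If $u$ is bounded and plurisubharmonic on $M$, then the function
$$\zeta\longmapsto\max\{u(x):\,p(x)=\zeta\}$$
is bounded and plurisubharmonic on $\C^2\setminus Z$. It extends across $Z$ and
is therefore equal to a constant $a$. Thus $u\le a$ almost everywhere, hence
everywhere, and $u$ takes the value $a$. By the maximum principle $u\equiv a$.
\end{Example}

The second example has the same quotient group and the opposite behavior.

\begin{Example}\label{E:yes}
Livn\'e \cite{Li} constructed smooth compact quotients $X=\B^2/\Lambda$ with a
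holomorphic map onto a curve $C$ of genus at least two. Take a $\Z^4$-covering
$\widetilde C\to C$, and let $M=\B^2/\Gm$ be a connected component of its
pull-back to $X$. The image of $\pi_1(X)$ in $\pi_1(C)$ has finite index, so
again $\Lambda/\Gm\cong\Z^4$ and $P_\Gm(2)<\infty$.

The Riemann surface $\widetilde C$ carries a nonconstant bounded subharmonic
function. Its composition with the surjective holomorphic map
$M\to\widetilde C$ is a nonconstant bounded plurisubharmonic function on $M$.
\end{Example}

By Theorem \ref{T:rob}, $s(\Gm)=2$ in both examples. So in both of them
$P_\Gm(s)$ converges exactly when $s\ge2$, and the limit set is the whole
sphere. In the only case left undecided by Theorem \ref{T:myr}, the answer is
therefore not determined by the range of convergence of the Poincar\'e series,
even together with the limit set and the group of the covering.

\end{document}
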